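\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\rest}{{\restriction}}
\newcommand{\Sealing}{\mathsf{Sealing}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\Rf}{\mathsf{Ref}}

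\title{Martin's Maximum and the generic absoluteness for the universally Baire sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Woodin's principle $\Sealing$ says that the universally Baire sets are the sets of reals of a model of determinacy whose theory, with parameters, is invariant under set forcing.

We show that, in the presence of a proper class of Woodin cardinals, Martin's Maximum implies $\Sealing$. The conclusion holds in $V$ itself: no cardinal is collapsed, and no supercompact cardinal or iterability hypothesis is assumed. In particular, $L(\Gamma^\infty,\bR)$ satisfies $\AD_\bR+$``$\Theta$ is regular'' in $V$ and in all of its generic extensions.

The proof uses no mice. Its main step constructs a coarse version of the condensing sets of the Core Model Induction.
\end{abstract}

\tableofcontents

\section{Introduction}

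Set theory has two principal sources of generic absoluteness. Large cardinals make the theory of $L(\bR)$ invariant under forcing, and forcing axioms assert that objects which could be added by forcing already exist. In this paper we show that Martin's Maximum ($\MM$) supplies an invariance principle of the first kind, one which concerns all the universally Baire sets at once.

We write $\Gamma^\infty$ for the collection of universally Baire sets of reals. For a generic $g$, we write $\Gamma^\infty_g$ and $\bR_g$ for the universally Baire sets and the reals of $V[g]$, and $A_g$ for the canonical extension of $A\in\Gamma^\infty$ to $V[g]$.

\begin{definition}[Woodin; see \cite{ST}]
$\Sealing$ consists of two assertions.
\begin{enumerate}
\item Whenever $g$ is set generic, $L(\Gamma^\infty_g,\bR_g)$ is a model of $\AD^+$ whose sets of reals are exactly the members of $\Gamma^\infty_g$.
\item Whenever $V[g]\subseteq V[h]$ are set generic extensions, the map $A\mapsto A_h$ extends to an elementary embedding of $L(\Gamma^\infty_g,\bR_g)$ into $L(\Gamma^\infty_h,\bR_h)$.
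\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume $\MM$ and that there is a proper class of Woodin cardinals. Then $\Sealing$ holds. Moreover, $L(\Gamma^\infty_g,\bR_g)\models\AD_\bR+$``$\Theta$ is regular'' for every set generic $g$, including the trivial one.
\end{theorem}

Only two consequences of $\MM$ are used.

\begin{definition}
$\Rf$ is the conjunction of the following.
\begin{enumerate}
\item The nonstationary ideal $\mathrm{NS}$ on $\omega_1$ is saturated.
\item If $\lambda\geq\omega_2$ and $S_0,S_1\subseteq[\lambda]^\omega$ are stationary, then there is $Z$ of size $\omega_1$ with $\omega_1\subseteq Z\subseteq\lambda$ such that both $S_i\cap[Z]^\omega$ are stationary in $[Z]^\omega$.
\end{enumerate}
\end{definition}

$\MM$ implies $\Rf$, and so does the Strong Reflection Principle (\cite{FMS}, \cite{FJ}).\footnote{For clause 2, use saturation to find disjoint stationary $T_i\subseteq\omega_1$ such that $S_i$ is projective stationary below $T_i$. Then reflect the projective stationary set of those $Y$ such that, for each $i<2$, $Y\cap\omega_1\in T_i$ implies $Y\in S_i$.} Thus Theorem \ref{main} is a consequence of the next theorem.

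\begin{theorem}\label{mainref}
The conclusion of Theorem \ref{main} follows from $\Rf$ and a proper class of Woodin cardinals.
\end{theorem}

The proof also restricts the models over which $\MM$ can be forced. The following applies, for instance, to any model of $V=\mathsf{Ultimate}\ L$ (see \cite{W}).

\begin{corollary}\label{cor}
Suppose there is a proper class of Woodin cardinals, and uncountably many reals are ordinal definable in models of the form $L(A,\bR)$ with $A\in\Gamma^\infty$. Then $\MM$ fails in every set generic extension that preserves $\omega_1$.
\end{corollary}

We next place these results in context.

\bigskip\noindent\textbf{Sealing and large cardinals}\medskip

Assume there is a proper class of Woodin cardinals. Woodin proved that $\Sealing$ holds after the powerset of a supercompact cardinal is collapsed to be countable (\cite[Theorem 3.4.17]{La04}; see \cite{MS} for a second proof). Sargsyan and Trang computed the consistency strength of $\Sealing$ over a mild base theory in \cite{ST}, and obtained it in collapse extensions of self-iterable universes in \cite{ST2}. The question left by this work was whether any established axiom implies $\Sealing$ outright. Poveda \cite{P} recently showed that a supercompact cardinal does, and thereby refuted the Ultimate-$L$ Conjecture.

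\bigskip\noindent\textbf{Forcing axioms and the Core Model Induction}\medskip

The introduction of \cite{ST} presents the Core Model Induction as an attempt to prove derived model theorems from hypotheses such as forcing axioms. The basic goal is to show that $L(\Gamma^\infty,\bR)\models\AD^+$ after a suitable collapse. The method requires a smallness assumption, and \cite{ST} identifies $\Sealing$ as the point where its present form stops working. Given the Woodin cardinals, Theorem \ref{main} attains this basic goal for $\MM$, with no smallness assumption and no collapse.

\bigskip\noindent\textbf{The proof and its sources}\medskip

Let $j:V\to M$ be a stationary tower embedding. We show that the universally Baire sets of any small generic extension of $V$ generate an elementary submodel of $L(j(\Gamma^\infty),\bR^M)$.

Section \ref{sec:ns} adapts Poveda's forcing argument \cite{P} to the nonstationary ideal. This controls those members of $j(\Gamma^\infty)$ that are represented by functions on $\omega_1$. It does not suffice, since we have no cardinal that can play the role of Poveda's supercompact above a given poset.

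Section \ref{sec:stable} uses reflection to pass from $\omega_1$ to all cardinals, for sets of reals that are suitably definable. Reflection of pairs was used for a similar purpose by Zoble \cite{Z}. The predicates we work with are closely related to the uB-powerset of \cite{MS}.

The remaining difficulty is that a witness to an existential statement about a set $B$ need not be ordinal definable from $B$ and a real. Section \ref{sec:cond} overcomes this by finding countably many norms under whose limits the whole theory of $L(\Gamma^\infty,\bR)$ is preserved. This family is a coarse analogue of the condensing sets of \cite{ST}. The closest coarse result is the theorem of Koschat, M\"uller and Sargsyan \cite{KMS} that the uB-powerset has cofinality $\omega$ after collapsing the powerset of a supercompact cardinal. Our construction uses the games of Moschovakis's periodicity theorems, and a back-and-forth argument modelled on the derived model representations of \cite{ST2} and \cite{MS}.

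\section{An overview of the universally Baire sets and their codes}

From now on we assume $\mathsf{ZFC}$ and a proper class of Woodin cardinals. We abbreviate $\Gamma^\infty$ by $\Gamma$, and we let $\Theta$ be the supremum of the Wadge ranks of its members. For a homogeneity system $\vec\mu$, let $S_{\vec\mu}$ be the set of reals $x$ whose tower $\vec\mu_x$ is wellfounded.

\begin{fact}[Martin, Steel, Woodin; see \cite{La04}, \cite{DMT}]\label{ub}\leavevmode
\begin{enumerate}
\item $\Gamma$ is closed under projective operations, countable joins and sharps, and each of its members has a scale in $\Gamma$. If $D\in\Gamma$, then $L(D,\bR)\models\AD^+$ and $\wp(\bR)\cap L(D,\bR)\subseteq\Gamma$. For each generic $g$ there is an elementary embedding $L(D,\bR)\to L(D_g,\bR_g)$ sending every set of reals $A$ to $A_g$.
\item Each $A\in\Gamma$ has the form $S_{\vec\mu}$ for systems $\vec\mu$ of arbitrarily high completeness, and $A_g=S_{\vec\mu}^{V[g]}$ if the forcing is smaller than the completeness. Conversely, $S_{\vec\mu}\in\Gamma$ for every sufficiently complete $\vec\mu$.
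\item Let $\gamma<\eta$ with $\eta$ Woodin, and let $X$ be a set of fewer than $\eta$ many $\eta^+$-complete measures. There is a Lipschitz map $F$, called a flipping function, from towers in $X$ to towers of $\gamma$-complete measures, such that in all ${<}\gamma$-generic extensions $F(t)$ is wellfounded exactly when $t$ is illfounded.
\end{enumerate}
\end{fact}

\begin{fact}\label{ad}
The following hold in $L(D,\bR)$ for every $D\in\Gamma$.
\begin{enumerate}
\item (Kunen; Martin and Steel \cite{MaSt}) Measures on ordinals below $\Theta$ are ordinal definable, and each Suslin, co-Suslin set is homogeneously Suslin via such measures.
\item (Woodin; see \cite{CK}) If $S$ is a set of ordinals, then every $\OD_S$ set of reals has an $\infty$-Borel code in $\HOD_S$.
\item (Woodin; see \cite{StTr}) A true $\Sigma^2_1(A)$ statement has a witness that is ordinal definable from $A$ and a real.
\item (Martin, Woodin; see \cite{La23}) If $\theta<\Theta$ is a limit point of the Solovay sequence, then the sets of Wadge rank below $\theta$ are the sets of reals of an inner model of $\AD_\bR$. In that model every subset of $[\bR]^\omega$ contains or avoids the set of closure points of some $f:\bR^{<\omega}\to\bR$ (Solovay \cite{So}).
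\end{enumerate}
\end{fact}

\subsection{The structure $\cH$}

For $\beta<\Theta$, let $\cH_\beta$ be the union of the transitive sets $a$ admitting a surjection $\rho:\bR\to a$ for which the relation $\rho(x)\in\rho(y)$ is in $\Gamma$ and has Wadge rank below $\beta$. Let $\cH=\bigcup_{\beta<\Theta}\cH_\beta$. Then $\cH_\beta\in\cH$, $\cH$ is closed under countable sequences, $\cf(\Theta)>\omega$, and $L(\cH)=L(\Gamma,\bR)$. Formulas over $\cH$ may always use $\bR$ as a parameter. By Fact \ref{ub}(1), the map $A\mapsto A_g$ induces a $\Delta_0$-elementary \emph{canonical embedding} $\cH\to\cH^{V[g]}$.

From here on, ``$\OD$'' means ordinal definable in $L(D,\bR)$ for some $D\in\Gamma$, and similarly for $\OD(B,x)$. Order the $\OD$ subsets of $\cH_\beta$ by the least Wadge rank of such a $D$, and then by the canonical wellordering in $L(D,\bR)$. Let $Q(\beta,\alpha)$ be the $\alpha$th of them; we call $\alpha$ its \emph{index}. The partial function $Q$ is $\Sigma_1$ over $\cH$.

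\begin{definition}
A predicate $N\subseteq\cH$ is \textbf{locally $\OD$} if $N\cap\cH_\beta$ is $\OD$ for every $\beta<\Theta$. We let $\cN$ be the set of locally $\OD$ predicates.
\end{definition}

Fix an enumeration $(t_n:n<\omega)$ of $\omega^{<\omega}$. For $c\in\Theta^\omega$, let $\mu^c_{t_n}=Q(c(2n),c(2n+1))$ when this is defined. Let $A_c$ be the set of $x$ such that, in $\cH$, the sequence $(\mu^c_{x\rest n}:n<\omega)$ is a countably complete tower of measures on tuples of ordinals. Then $A_c\in\Gamma$. We say that $c$ is a \emph{code} for $A_c$ if the $\mu^c_t$ form a homogeneity system in $\cH$. By the Coding Lemma, $\wp(\kappa)\cap\cH$ is computed by every $L(D,\bR)$ whose $\Theta$ exceeds $\kappa$. It follows that $c\mapsto A_c$ is $\Sigma_1$ on codes. By Fact \ref{ad}(1), every member of $\Gamma$ has a code.

\subsection{Tower extensions and virtual ordinals}

A \emph{tower extension at $\delta$} consists of a Woodin cardinal $\delta$, a generic $K$ for the countable stationary tower $\mathbb{Q}_{<\delta}$, and the associated embedding $j:V\to M$. Thus $j(\omega_1)=\delta$, and $M$ is closed under $\omega$-sequences in $V[K]$. A set $S\subseteq[X]^\omega$ in $V_\delta$ contains a club if and only if $j[X]\in j(S)$ for every $K$. Call $g$ \emph{small} if $g\in V[K]$ is $V$-generic for a poset in $V_\delta$. Every condition of such a poset belongs to a small generic.

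\begin{lemma}\label{transfer}
In a tower extension, let $W$ be an inner model and $k:W\to M$ be elementary. Suppose the reals of $V[K]$ lie in a set generic extension of $W$. Let $h\in V[K]$ be hereditarily countable and generic over $W$, let $B\in\Gamma^{W[h]}$, and let $B^*$ be the extension of $B$ to the reals of $V[K]$. If $\vec\mu\in W[h]$ is a sufficiently complete system for $B$ consisting of measures of $W$, then $S^M_{k\circ\vec\mu}=B^*$.
\end{lemma}

\begin{proof}
We have $k\circ\vec\mu\in M$ by closure. If $x\notin B^*$, then $\vec\mu_x$ is illfounded, and $k$ maps a descending sequence witnessing this to one for $k\circ\vec\mu_x$. If $x\in B^*$, let $F\in W$ be a flipping function for a small set of measures covering $\vec\mu$. Then $F(\vec\mu_x)$ is illfounded. Hence so is $k(F)(k\circ\vec\mu_x)$, and therefore $k\circ\vec\mu_x$ is wellfounded.
\end{proof}

Taking $W=V$, we see that $B_K\in j(\Gamma)$ whenever $g$ is small and $B\in\Gamma^{V[g]}$. We write
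\[\pi:\cH^{V[g]}\to\cH^M\]
for the resulting $\Delta_0$-elementary embedding. It agrees with $j$ on $\cH^V$.

A \emph{virtual ordinal of level $\lambda$} is an ordinal below the $\Theta$ of $V^{\Coll(\omega,\lambda)}$. By homogeneity, for $\lambda<\lambda'$ the canonical map from level $\lambda$ to level $\lambda'$ is in $V$ and does not depend on the generics. We identify virtual ordinals along these maps, and regard each $\beta<\Theta$ as a virtual ordinal. Passing to a collapse extension of $V[K]$ shows that, for $\xi$ of level $\lambda<\delta$, the ordinal $\pi(\xi)$ does not depend on the small generic used to compute it. Consequently:
\begin{quote}
$(\ast)$ A $\Sigma_1$ statement about virtual ordinals and hereditarily countable sets from $V$ that holds in $\cH^{V[g]}$ for one $g\subseteq\Coll(\omega,\lambda)$ holds of their $\pi$-images in every tower extension at any $\delta>\lambda$.
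\end{quote}
The same is true for $\lambda$-sequences in $V$ of virtual ordinals, and for parameters from $\cH^V$.

\begin{lemma}\label{rep}
Let $\xi$ be a virtual ordinal of level $\lambda$, and let $\delta>\lambda$ be Woodin. There is $e_\xi:[\lambda]^\omega\to\Theta$ with the following properties.
\begin{enumerate}
\item $j(e_\xi)(j[\lambda])=\pi(\xi)$ in every tower extension at $\delta$.
\item For each $Z\subseteq\lambda$ of size $\omega_1$ there is a virtual ordinal $\xi^Z$ of level $\omega_1$ such that $j(e_\xi)(j[Z])=\pi(\xi^Z)$ in every tower extension at $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Coll(\omega,\lambda)$ with $\lambda^{<\omega}$. Let $\dot\mu$ name a sufficiently complete system of $V$-measures for a prewellordering of length $\xi$. If $S_{\dot\mu^k}$ is a prewellordering of one fixed length for comeager many $k\in Y^\omega$, let $e_\xi(Y)$ be that length. Otherwise let $e_\xi(Y)=0$. The $V$-generic $k$ are comeager in $V[K]$, so Lemma \ref{transfer} gives (1).

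For (2), let $X$ be the set of measures that conditions in $Z^{<\omega}$ decide to be entries of $\dot\mu$. It is countable in $V^{\Coll(\omega,\omega_1)}$, and there the set of wellfounded towers from $X$ is universally Baire. By Lemma \ref{transfer}, $\pi$ maps this set to the set of wellfounded towers from $j[X]$. Let $\xi^Z$ be the result of applying the definition of $e_\xi$ to $Z$ in $V^{\Coll(\omega,\omega_1)}$.
\end{proof}

Clause (1) determines $e_\xi$ modulo a club. Since one function can serve any two values of $\delta$, it is independent of $\delta$ modulo a club. We write $\xi[Y]=e_\xi(Y\cap\lambda)$.

\section{The generic ultrapower by the nonstationary ideal}\label{sec:ns}

For the rest of the paper we assume $\Rf$. The first lemma is a known form of the strong Chang conjecture (compare \cite{DS}).

\begin{lemma}\label{end}
Suppose $\cf(\mu)>\omega_1$, $\theta$ is a sufficiently large regular cardinal, and $Y\prec H_\theta$ is countable with $\mu\in Y$. For every $x\in V_\mu$ there are a countable $Y'\prec H_\theta$ and $y\in Y'\cap V_\mu$ such that $Y\subseteq Y'$, $Y'\cap\omega_1=Y\cap\omega_1$, $x\in y$ and $|y|\leq\omega_1$.
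\end{lemma}

\begin{proof}
Call a countable $X\subseteq V_{\mu+1}$ good if every $x\in V_\mu$ lies in some $y\in V_\mu$ of size at most $\omega_1$ such that $f(y)\in X$ for all $f:V_\mu\to\omega_1$ in $X$. It suffices to show that club many $X$ are good, since we may then take $Y'=\{f(y):f\in Y\}$.

Otherwise, reflection gives a continuous increasing chain $(X_\nu:\nu<\omega_1)$ whose union contains $\omega_1$ and which has stationarily many bad members. Let $x_\nu$ witness the badness of $X_\nu$, and let $y$ be the set of all the $x_\nu$. For club many $\nu$ we have $f(y)\in X_\nu$ for all relevant $f\in X_\nu$. This is a contradiction.
\end{proof}

For countable $Y\prec H_\theta$, let $Y^+=\{f(Y\cap\omega_1):f\in Y\}$. Then $Y\subseteq Y^+\prec H_\theta$. If $b:\omega_1\to\eta$ is a bijection in $Y$, then $\otp(Y\cap\eta)=\otp(b[Y\cap\omega_1])\in Y^+$. Hence $\otp(Y\cap\omega_2)\leq Y^+\cap\omega_1$.

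\begin{lemma}\label{twostep}
If $S,T\subseteq\omega_1$ are stationary, then stationarily many $Y\prec H_\theta$ satisfy $Y\cap\omega_1\in S$ and $Y^+\cap\omega_1\in T$.
\end{lemma}

\begin{proof}
Work in a larger $H_{\theta'}$, and start with a hull $Y_0$ that has a given club as an element and satisfies $Y_0\cap\omega_1\in S$. Use Lemma \ref{end} to build a continuous chain $(Y_\nu:\nu<\omega_1)$ in which $Y_\nu\cap\omega_1$ is constant and $\sup(Y_\nu\cap\omega_2)$ increases. The ordinals $Y_\nu^+\cap\omega_1$ form a club, so one of them is in $T$.
\end{proof}

Let $\mathbb{B}=\wp(\omega_1)/\mathrm{NS}$. The next proof is Poveda's argument from \cite[Section 2]{P}, with $\mathbb{B}$ in place of the tower and Lemma \ref{end} in place of supercompactness.

\begin{proposition}\label{ground}
Let $G\subseteq\mathbb{B}$ be generic and $M_1=\mathrm{Ult}(V,G)$. Every set of ordinals in $V[G]$ belongs to $M_1[H]$ for some $H\in V[G]$ that is set generic over $M_1$.
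\end{proposition}

\begin{proof}
Suppose $T\in\mathbb{B}$ forces that $\dot a$ is a counterexample. Choose a limit ordinal $\lambda$ with $\mathbb{B},\dot a\in V_\lambda$, a sufficiently correct $\mu>\lambda$ of cofinality above $\omega_1$, and a large $\theta$. Let $\mathbb{X}$ consist of the countable $Y\prec H_\theta$ that contain these objects and have $Y\cap\omega_1=\alpha_0$, ordered by reverse inclusion. Here $\alpha_0\in T$ is chosen so that $\mathbb{X}\neq\emptyset$. This poset is $\sigma$-closed.

The map $Y\mapsto Y\cap V_{\lambda+\omega}$ is a projection onto its range $\mathbb{X}_*\in V_\mu$. Indeed, suppose $Y\cap V_{\lambda+\omega}\subseteq Y'$. Then $\{f(z):f\in Y,\ z\in Y'\cap V_{\lambda+\omega}\}$ is a condition with the same image as $Y'$, because $f\cap(V_{\lambda+n}\times V_{\lambda+n})\in Y'$ for all $f\in Y$ and $n<\omega$.

Force with $\mathbb{X}$, and let $X$ be the intersection of $V_\mu$ with the union of the generic. The induced generic for $\mathbb{X}_*$ is $H=\{Y\in\mathbb{X}_*:Y\subseteq X\}$. Let $\rho:\bar X\to V_\mu$ be the inverse of the transitive collapse of $X$, and let $\bar G=\{S:\alpha_0\in\rho(S)\}$. By saturation, $\bar G$ is generic over $\bar X$, and it contains $\rho^{-1}(T)$.

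The ultrapower of $\bar X$ by $\bar G$ is isomorphic to $X^+=\{f(\alpha_0):f\in X\}$. By Lemma \ref{end} and genericity, each $x\in V_\mu$ lies in a member of $X$ of size at most $\omega_1$. In particular $X\cap\omega_2^V$ is cofinal in $\omega_2^V$, so it has uncountable order type, and therefore $\omega_1\subseteq X^+$. It follows that $X^+=V_\mu$. So the ultrapower is $V_\mu$, and the ultrapower map is $\rho$.

Thus $X\cap V_{\lambda+\omega}\in\bar X[\bar G]$, and so $H\in\bar X[\bar G]$. On the other hand, $\rho^{-1}(\dot a)^{\bar G}$ is computed from $X\cap V_{\lambda+\omega}$, so it lies in $V_\mu[H]$. This contradicts what $\rho^{-1}(T)$ forces over $\bar X$.
\end{proof}

Given $S\subseteq\omega_1$, say that a property of $Y$ holds \emph{almost everywhere on $S$} if it holds for all $Y$ in some club with $Y\cap\omega_1\in S$.

\begin{corollary}\label{low}\leavevmode
\begin{enumerate}
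\item Let $F:\omega_1\to\cH$. In any tower extension, $j(F)(\omega_1^V)\in\pi[\cH^{V[g]}]$ for some small $g\subseteq\Coll(\omega,2^{\omega_1})$.
\item Let $\xi$ be a virtual ordinal. Every stationary subset of $\omega_1$ contains a stationary $S$ for which there is a virtual ordinal $\xi'$ with $\xi[Y^+]=\xi'[Y]$ almost everywhere on $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
In a tower extension, $G=\{S\subseteq\omega_1:\omega_1^V\in j(S)\}$ is generic for $\mathbb{B}$ by saturation. Let $j_G:V\to M_1$ be its ultrapower and $k:M_1\to M$ the factor map.

For each $\eta$, Proposition \ref{ground} gives one $H\in V[G]$ such that $M_1[H]$ contains all nice $\Coll(\omega,\eta)$-names for reals from $V[G]$. Hence the reals of any generic extension of $V[G]$, such as $V[K]$, lie in a generic extension of $M_1$. So if $h$ is trivial or is $V[G]$-generic for a collapse, the trees for any $B\in\Gamma^{M_1[h]}$ define a set $\tilde B\in\Gamma^{V[G][h]}$.

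For trivial $h$ we have $k(B)=\tilde B_K$, since $k$ embeds these trees into their images. As $j(F)(\omega_1^V)=k(j_G(F)(\omega_1^V))$, this gives (1).

For (2), let $\lambda$ and $\dot\mu$ be as in Lemma \ref{rep}. For $Y=j[H_\theta]$ we have $Y^+\cap j(\lambda)=k[j_G(\lambda)]$. Comeager many $h\in j_G(\lambda)^\omega$ are $V[G]$-generic. For such $h$, let $B$ be the set given by the system $j_G(\dot\mu)^h$ in $M_1[h]$. By Lemma \ref{transfer}, the system $j(\dot\mu)^{k\circ h}$ defines $\tilde B_K$ in $M$. Thus $j(e_\xi)(Y^+\cap j(\lambda))$ is the $\pi$-image of a virtual ordinal computed in $V[G]$ without reference to $K$. Let $S$ decide this virtual ordinal to be $\xi'$.
\end{proof}

\section{Stable predicates}\label{sec:stable}

For $N\in\cN$ and virtual ordinals $\xi,\zeta$, let
\[E_N(\xi,\zeta)=\{Y:N\cap\cH_{\xi[Y]}=Q(\xi[Y],\zeta[Y])\}.\]
We call $N$ \emph{stable} if each $E_N(\xi,\zeta)$ contains a club or is nonstationary. Equivalently, the truth of $j(N)\cap\cH^M_{\pi(\xi)}=Q^M(\pi(\xi),\pi(\zeta))$ does not depend on the tower extension. A sequence of predicates is treated as a single predicate by taking its join.

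\subsection{A zero-one law}

\begin{proposition}\label{zeroone}
Let $\lambda\geq\omega_2$, $a\subseteq\lambda^{<\omega}$ and $b\in\cH$. For $i<\lambda$, let $\xi_i$ be a virtual ordinal of level $\lambda$ and let $N_i$ be stable. If $\phi$ is $\Sigma_1$, then the truth of
\[(\cH^M,\in,(j(N_i))_{i<\lambda})\models\phi[\lambda,a,j(b),(\pi(\xi_i))_{i<\lambda}]\]
is the same in all tower extensions at Woodin cardinals above $\lambda$.
\end{proposition}

\begin{proof}
Let $S$ be the set of $Y\in[\lambda]^\omega$ such that, identifying $Y$ with its order type,
\[(\cH,\in,(N_i)_{i\in Y})\models\phi[Y,a\cap Y^{<\omega},b,(\xi_i[Y])_{i\in Y}].\]
The statement in question says that $j[\lambda]\in j(S)$. Suppose $S$ and its complement are both stationary, and reflect them to some $Z$ of size $\omega_1$. Fix a continuous filtration $(Z_\nu:\nu<\omega_1)$ of $Z$. The set $\{\nu:Z_\nu\in S\}$ is stationary and costationary, so $j[Z]\in j(S)$ holds in some tower extensions and fails in others.

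When $Z_\nu\in S$, let $F(\nu)$ consist of a witness to $\phi$, a $\beta$ such that $\cH_\beta$ contains the witness and the parameters, the indices of the sets $N_i\cap\cH_\beta$ for $i\in Z_\nu$, and witnesses to these values of $Q$. Take a tower extension with $j[Z]\in j(S)$, and apply Corollary \ref{low}(1) to $F$. We obtain a small $g$ and virtual ordinals $\beta$ and $(\alpha_i)_{i\in Z}$ such that
\begin{enumerate}
\item[(a)] $j(N_i)\cap\cH^M_{\pi(\beta)}=Q^M(\pi(\beta),\pi(\alpha_i))$ for $i\in Z$, and
\item[(b)] in $V[g]$, $(\cH_\beta,\in,(Q(\beta,\alpha_i))_{i\in Z})\models\phi[Z,a\cap Z^{<\omega},b,(\xi_i^Z)_{i\in Z}]$,
\end{enumerate}
where $b$ is identified with its canonical image. By stability, (a) holds in every tower extension. In particular the sequence $(\alpha_i)_{i\in Z}$ is in $V$. By $(\ast)$, the $\pi$-image of (b) also holds in every tower extension. By Lemma \ref{rep}(2), we then always have $j[Z]\in j(S)$, a contradiction.
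\end{proof}

\begin{proposition}\label{stable}
Every locally $\OD$ predicate is stable.
\end{proposition}

\begin{proof}
Fix $N$ and write $E$ for $E_N$. Call a stationary $S\subseteq\omega_1$ \emph{adequate} if for every $h:\omega_1\to\Theta$ there are $\xi_1,\zeta_1$ such that, almost everywhere on $S$, we have $\xi_1[Y]\geq h(Y\cap\omega_1)$ and $Y\in E(\xi_1,\zeta_1)$.

\medskip\textit{Claim 1.} Every stationary set has an adequate subset.

If $\cf(\Theta)>\omega_1$, let $\xi_1<\Theta$ bound $h$ and let $\zeta_1$ be the index of $N\cap\cH_{\xi_1}$. So suppose $(\gamma_\nu:\nu<\omega_1)$ is increasing, continuous and cofinal in $\Theta$, and let $\iota_\nu$ be the index of $N\cap\cH_{\gamma_\nu}$. In one tower extension, Corollary \ref{low}(1) gives $\xi_0,\zeta_0$ with $j(\vec\gamma)_{\omega_1^V}=\pi(\xi_0)$ and $j(\vec\iota\,)_{\omega_1^V}=\pi(\zeta_0)$. Equivalently, in $M$,
\[\pi(\xi_0)=\sup_{\nu<\omega_1^V}\pi(\gamma_\nu)\quad\text{and}\quad Q(\pi(\xi_0),\pi(\zeta_0))=\bigcup_{\nu<\omega_1^V}Q(\pi(\gamma_\nu),\pi(\iota_\nu)).\]
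By Proposition \ref{zeroone} with no predicates, this holds in all tower extensions. So club many $Y$ lie in $E(\xi_0,\zeta_0)$ and satisfy $\xi_0[Y]=\sup(Y\cap\Theta)$. The same is then true of $Y^+$ for club many $Y$, and $h(Y\cap\omega_1)\in Y^+$ when $h\in Y$. Apply Corollary \ref{low}(2) to $\xi_0$ and $\zeta_0$, and take $\xi_1=\xi_0'$ and $\zeta_1=\zeta_0'$.

\medskip\textit{Claim 2.} If $S$ is adequate, then each $E(\xi,\zeta)$ holds almost everywhere on $S$ or fails almost everywhere on $S$.

Otherwise reflect the two stationary sets to some $Z$, with filtration $(Z_\nu:\nu<\omega_1)$. Choose $\xi_1,\zeta_1$ for the function $h(\nu)=\xi[Z_\nu]$. Among the tower extensions with $\omega_1^V\in j(S)$, some satisfy $j[Z]\in j(E(\xi,\zeta))$ and some do not. But in all of them this statement is equivalent to
\[M\models Q(\pi(\xi_1),\pi(\zeta_1))\cap\cH_{\pi(\xi^Z)}=Q(\pi(\xi^Z),\pi(\zeta^Z)).\]
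This contradicts Proposition \ref{zeroone} with no predicates.

\medskip Now suppose $E(\xi,\zeta)$ is stationary and costationary. By saturation, a stationary set of $Y$'s remains stationary when $Y\cap\omega_1$ is restricted to some member of any given maximal antichain of $\mathbb{B}$. So the claims give stationary $T_0,T_1$ such that $E(\xi,\zeta)$ holds almost everywhere on $T_0$ and fails almost everywhere on $T_1$. Take an adequate $S$ on which Corollary \ref{low}(2) provides $\xi'$ and $\zeta'$. Almost everywhere on $S$,
\[Y\in E(\xi',\zeta')\iff Y^+\in E(\xi,\zeta).\]
By Lemma \ref{twostep} for $T_0$ and $T_1$, both truth values occur stationarily often. This contradicts Claim 2.
\end{proof}

\subsection{Capturing definable sets}

\begin{proposition}\label{capture}
Fix a tower extension at $\delta$ and a small $g$. Let $\fn\in V[g]$ be an $\omega$-sequence from $\cN$, and let $b\in\cH^{V[g]}$. Every set of reals that is $\Sigma_1$ over $(\cH^M,\in,j\circ\fn)$ in the parameter $\pi(b)$ has the form $C_K$ with $C\in\Gamma^{V[g]}$.

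In particular, if $\fn\in V$, then every set of reals that is $\Sigma_1$ with parameters over $(\cH,\in,\fn)$ is in $\Gamma$.
\end{proposition}

\begin{proof}
We may assume that $b$ is a set of reals $B$. Write $\Phi(\fn,B,x)$ for the $\Sigma_1$ statement. Let $\mathbb{P}$ be the poset, with names $\dot\fn$ and $\dot B$. Fix $\lambda\geq2^\delta$ and a Woodin cardinal $\delta'>\lambda$, and identify $\mathbb{P}\times\Coll(\omega,\lambda)$ with $\lambda^{<\omega}$. Let $\dot\mu$ be a $\mathbb{P}$-name for a system for $\dot B$ that is sufficiently complete for both $\delta$ and $\delta'$.

\medskip\textit{Claim.} For each name $\dot x$ for a real there is $D_{\dot x}\subseteq\lambda^{<\omega}$ in $V$ such that, for every tower extension $j':V\to M'$ at $\delta'$ and every $V$-generic $k\in\lambda^\omega\cap M'$,
\[M'\models\Phi(j'\circ\dot\fn^k,\pi(\dot B^k),\dot x^k)\iff k\text{ meets }D_{\dot x}.\]

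Let $\dot c$ name a code for $\dot B$. List the possible entries of $\dot c$ and $\dot\fn$ as $(\xi_i)_{i<\lambda}$ and $(N_i)_{i<\lambda}$. Let $a\subseteq\lambda^{<\omega}$ record how conditions decide the entries of $\dot c$, $\dot\fn$ and $\dot x$.

Work in $M'$. For $\beta<\Theta$, let $s_\beta$ be a canonical set of ordinals coding $\beta$, $a$, $(\pi(\xi_i))_{i<\lambda}$ and the indices of the sets $j'(N_i)\cap\cH_\beta$. Let $E_\beta$ be the set of $k\in\lambda^\omega$ that decide all these entries and for which $\pi\circ\dot c^k$ is a code and $\Phi(j'\circ\dot\fn^k,A_{\pi\circ\dot c^k},\dot x^k)$ has a witness in $\cH_\beta$. Then $E_\beta$ is $\OD(s_\beta)$.

Consider the subsets of $\lambda^{<\omega}$ that lie in some model $\HOD_{s_\beta}^{L(D,\bR)}$, where $\beta$ is below the Wadge rank of $D$. Wellorder them by the least such rank, then by $\beta$, and then canonically. Each has countably many predecessors, since its predecessors are wellordered in a model of $\AD$. For $\alpha<\delta'$, the statement ``$p$ belongs to the $\alpha$th set'' is $\Sigma_1$ in the data of Proposition \ref{zeroone}, once $\lambda$ there is enlarged beyond $\alpha$. So the $\alpha$th set does not depend on the tower generic, and it belongs to $V$. Therefore every $V$-generic $k$ is generic over all these models.

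For each $\beta$, Fact \ref{ad}(2) gives such a model $W$ over which ``$k\in E_\beta$'' is decided by the forcing relation. (Apply the fact to the set of reals that code a member of $E_\beta$ together with an enumeration of $\lambda$, and add the enumeration generically.) The $W$-generics are comeager. Hence a $V$-generic $k$ lies in $E_\beta$ if and only if $E_\beta$ is comeager below some initial segment of $k$. Let
\[D_{\dot x}=\{p:\text{for some }\beta,\ E_\beta\text{ is comeager below }p\}.\]
By Proposition \ref{zeroone}, this set does not depend on the tower extension. The claim follows.

\medskip By the claim, Lemma \ref{transfer} and normality, there is in $V$ a club of countable $Y\prec H_{\lambda^+}$ with the following property. For all $\dot x\in Y$ and all $Y$-generic $k\in(Y\cap\lambda)^\omega$, the statement $\Phi(\dot\fn^k,S_{\dot\mu^k},\dot x^k)$ holds exactly when $k$ meets $D_{\dot x}$.

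Let $T^+\in V$ be the tree of attempts to build such $Y,\dot x,k$ with $k$ meeting $D_{\dot x}$, projected to the triple $(\dot\fn^k,\dot\mu^k,\dot x^k)$. Define $T^-$ in the same way, with $k$ meeting a condition incompatible with all of $D_{\dot x}$. In $V$, every triple in $p[T^+]$ satisfies $\Phi$, and no triple in $p[T^-]$ does. So the projections are disjoint, absolutely.

The sections of these trees at $(\fn,\dot\mu^g)$ belong to $V[g]$. Their projections cover the reals of every $\Coll(\omega,\lambda)$-extension of $V[g]$, as witnessed by $Y=H_{\lambda^+}^V$ in a further collapse. In particular they cover the reals of $V[K]$. Applying $j$ pointwise to a branch and using Lemma \ref{transfer}, we see that a real $x\in V[K]$ is in the first projection exactly when $M\models\Phi(j\circ\fn,B_K,x)$. Since $\lambda$ can be arbitrarily large, the proposition follows.
\end{proof}

\begin{corollary}\label{cross}
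The following hold in $V$ and in all its generic extensions.
\begin{enumerate}
\item For each $B\in\Gamma$ there is $F\in\Gamma$ such that every set of reals that is $\OD(B,x)$ for some real $x$ is Wadge reducible to $F$.
\item For each $\beta$, the sequence of all the sets $Q(\beta,\alpha)$ belongs to $\cH$ and is $\OD$.
\item For each $X\in\cH$, the club filter on $[X]^\omega$ is an ultrafilter on the sets in $\cH$. Its restriction to them is definable over $\cH$, and for cofinally many $D$ its restriction to the sets in $L(D,\bR)$ is $\OD(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to prove these in $V[g]$ for $g$ small. By Proposition \ref{capture}, the relation ``$y$ is $\OD(B_K,x)$'' of $M$ is $C_K$ for some $C\in\Gamma^{V[g]}$. The canonical wellorderings of its sections are also in $j(\Gamma)$, so the sections are countable. Let $F\in\Gamma^{V[g]}$ be a total function uniformizing the complement of $C$. In $V[g]$, the real $F(x)$ is not $\OD(B,x)$, since $\pi$ preserves $\Sigma_1$ statements. So $F$ is not $\OD(B,x)$ for any $x$, and Wadge's lemma gives (1).

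If $B$ codes $\cH_\beta$, then by Fact \ref{ad}(3) each $\OD$ subset of $\cH_\beta$ is already ordinal definable in $L(F,\bR)$. This gives (2). Iterating (1), we see that the limit Solovay points of the models $L(D,\bR)$ are cofinal in $\Theta$. Now Fact \ref{ad}(4) gives (3).
\end{proof}

The next argument is a variant of Kunen's and Martin's analysis of measures.

\begin{proposition}\label{envelope}
Suppose $N\subseteq\cH$ agrees with some $\OD$ set on each countable subset of $\cH$. Then $N\in\cN$. Consequently $\cN$ is closed under first order definability over $\cH$ with ordinal parameters.
\end{proposition}

\begin{proof}
Fix $\beta$, and let $(Q_\alpha:\alpha<\kappa)$ list the $\OD$ subsets of $\cH_\beta$. Let $\sigma$ range over the countable subsets of $\cH_\beta\cup\kappa$. We claim that for club many $\sigma$, every trace $Q_\alpha\cap\sigma$ equals $Q_{\alpha'}\cap\sigma$ for some $\alpha'\in\sigma$.

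If not, then by Corollary \ref{cross} there is a least exception $\alpha(\sigma)$ for club many $\sigma$. The set
\[X=\{b:b\in Q_{\alpha(\sigma)}\text{ for club many }\sigma\}\]
is $\OD$, say $X=Q_{\alpha'}$. By normality, club many $\sigma$ satisfy $X\cap\sigma=Q_{\alpha(\sigma)}\cap\sigma$ and $\alpha'\in\sigma$. This contradiction proves the claim. By Fodor's lemma, one $\alpha$ now satisfies $N\cap\cH_\beta\cap\sigma=Q_\alpha\cap\sigma$ for stationarily many $\sigma$. Hence $N\cap\cH_\beta=Q_\alpha$.

For the second assertion, only the existential quantifier needs attention. Let $P\in\cN$. On any countable set, $\exists y\,P(x,y)$ agrees with $\exists y\in\cH_\beta\,P(x,y)$ for large enough $\beta$.
\end{proof}

\section{Condensing families}\label{sec:cond}

A \emph{tuple} is a finite sequence whose entries are reals or members of $\Theta^\omega$. A \emph{norm} is a locally $\OD$ prewellordering of the tuples of some shape; we identify it with its rank function. By Proposition \ref{envelope}, each coordinate function is a norm, and norms are closed under finite lexicographic products and composition with projections. Given a countable $\fn\subseteq\cN$, a sequence of tuples is \emph{$\fn$-convergent} if every coordinate, and every norm in $\fn$ of the right shape, is eventually constant on it. Its \emph{limit} is the coordinatewise limit.

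Let $J_1(\cH)=\cH$, and continue the Jensen hierarchy from there. A \emph{standard structure} is one of the following:
\begin{enumerate}
\item $(L(\cH),\in,\Gamma)$ with constants for the first $\omega$ Silver indiscernibles;
\item $(J_\alpha(\cH),\in,\Gamma)$, where $\alpha$ is least such that an unbounded function $\bR\to\Theta$ is definable with parameters over $J_\alpha(\cH)$, if there is such an $\alpha$.
\end{enumerate}
For a standard structure $\fM$ and a formula $\phi$, let $P_\phi$ be the set of tuples that satisfy $\phi$ in $\fM$ when each entry $c\in\Theta^\omega$ is replaced by $A_c$.

\begin{definition}
A countable $\fn\subseteq\cN$ is \textbf{condensing} for $\fM$ if, for every $\phi$, the limit of each $\fn$-convergent sequence from $P_\phi$ belongs to $P_\phi$.
\end{definition}

\begin{theorem}\label{cond}
Let $\fM$ be a standard structure such that every $P_\phi$ is locally $\OD$. Then there is a condensing family for $\fM$.
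\end{theorem}

The proof occupies this section.

\subsection{Moving codes by $j$}

\begin{lemma}\label{base}
There are countably many norms such that both ``$x\in A_c$'' and ``$x\notin A_c$'' pass to the limit of any sequence that converges with respect to them.
\end{lemma}

\begin{proof}
Write $\mu_n=\mu^c_{x\rest n}$, and compute ultrapowers in $\cH$. For $x\notin A_c$, use first the least $n\leq\omega$ at which $(\mu_n)$ ceases to be a tower of measures. If it is a tower, use also the entries of the leftmost sequence $(\alpha_n)$ with $\alpha_{n+1}<i_{\mu_n,\mu_{n+1}}(\alpha_n)$. These norms clearly work.

For $x\in A_c$, use first the least $\kappa$ such that each $\mu_n$ lives on a subset of $\kappa^n$. For countable $\sigma\subseteq\wp(\kappa^{<\omega})\cap\cH$, let $f_\sigma$ be the leftmost thread through the sets $\bigcap(\sigma\cap\mu_n)$. As the $n$th norm, use the function $\sigma\mapsto f_\sigma(n)$ modulo the club filter. Suppose a sequence converges, and let $X_n$ have measure one for the $n$th measure of the limit tower. Choose $\sigma$ containing all the $X_n$ and lying in the countably many clubs that witness convergence. The threads $f_\sigma$ along the sequence converge to a thread through the $X_n$.

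All these prewellorderings are definable over $\cH$, so they are norms by Proposition \ref{envelope}.
\end{proof}

The limit property in Lemma \ref{base} used only Corollary \ref{cross}, so it holds in every generic extension. By homogeneity, there are trees $T^+_\lambda,T^-_\lambda\in V$ which in $V^{\Coll(\omega,\lambda)}$ project to $\{(c,x):x\in A_c\}$ and to its complement.

Fix a tower extension at a large $\delta$, and a small $g$ that collapses $\cN$ to be countable. Let $\fn\in V[g]$ enumerate $\cN$. The next lemma says that a code still describes the same set when it is moved by $j$ instead of $\pi$.

\begin{lemma}\label{move}
Let $C\in\Gamma^{V[g]}$. There are $\lambda$ and a sequence $c\in V[K]$ of virtual ordinals of level $\lambda$ such that, in $M$, for club many $Y\in[j(\lambda)]^\omega$, the sequence $(j(e_{c(n)})(Y):n<\omega)$ is a code for $C_K$.
\end{lemma}

\begin{proof}
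Let $\lambda=2^\delta$, and let $c$ be the canonical image at level $\lambda$ of a code for $C$. The model $V[K]$ is contained in a $\Coll(\omega,\lambda)$-extension of $V[g]$. So for each real $x\in M$, we have $(c,x)\in p[T^+_\lambda]$ if $x\in C_K$, and $(c,x)\in p[T^-_\lambda]$ otherwise.

Let $d=j\circ c\in M$. Applying $j$ to branches, we see that in $M$ the sections $j(T^+_\lambda)_d$ and $j(T^-_\lambda)_d$ project to $C_K$ and its complement. In a $\Coll(\omega,j(\lambda))$-extension of $M$, the sequence $d$ is a code, because being a code depends only on finite initial segments. There these sections project to $A_d$ and its complement. By absoluteness of wellfoundedness, $A_d$ is the canonical extension of $C_K$. Now apply Lemma \ref{rep}(1) inside $M$.
\end{proof}

\subsection{Extending convergent sequences}

For the rest of the section we work in $M$, and ``convergent'' means $(j\circ\fn)$-convergent. We write $P_\phi$ for $j(P_\phi)$, and ``norm'' refers to the $j$-image of a norm of $V$.

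\begin{lemma}[Absorption]\label{absorb}
Let $(s_i)$ be convergent.
\begin{enumerate}
\item For every real $x$ there are a subsequence $(s_{i_n})$ and reals $x_n$ such that $(s_{i_n},x_n)$ converges and $\lim x_n=x$.
\item For every $C\in\Gamma^{V[g]}$ there are a subsequence $(s_{i_n})$ and $c_n\in(\Theta^M)^\omega$ such that $(s_{i_n},c_n)$ converges and $\lim c_n$ is a code for $C_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2). Let $N^n\in V$ be the lexicographic product of the first $n$ norms in $\fn$ of the shape of $(s_i,c)$. We first make some definitions in $V$.

Given a countable nonempty $\sigma\subseteq\Theta$ and $u\in\Theta^{<\omega}$, consider the game in which I and II alternately play the entries of $z$ and $z'$ in $\sigma^\omega$, with I moving first. Player II wins if
\[N^n(s,u^\frown z)\leq N^n(s',u^\frown z').\]
The payoff is in $\cH$, so the game is determined. By the proof of the First Periodicity Theorem \cite[6B]{Mo}, ``II wins'' is a prewellordering of the tuples $s,s'$. Put $s\preceq^n_{u,\kappa}s'$ if II wins for club many $\sigma\in[\kappa]^\omega$. By Corollary \ref{cross}(3) this is again a prewellordering. By Proposition \ref{envelope} it is locally $\OD$ as a relation of $(s,s',u,\kappa)$.

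Let $c$ and $\lambda$ be as in Lemma \ref{move}, and let $\kappa$ be a virtual ordinal of level $\lambda$ above all the $c(n)$. For each $n$ define in $V$
\[s\mathrel{L_n}s'\iff\text{for club many }Y,\ \ s\preceq^n_{(c\rest n)[Y],\,\kappa[Y]}s'.\]
This definition uses only the finite sequence $c\rest n$. By Propositions \ref{zeroone} and \ref{stable}, each instance holds on a club or fails on a club. So on any countable set, $L_n$ agrees with $\preceq^n_{u,\kappa'}$ for some ordinals $u,\kappa'$ below $\Theta$. It follows that $L_n$ is a prewellordering and, by Proposition \ref{envelope}, a norm. \emph{Hence $L_n$ occurs in $\fn$, although $C$ was chosen after $\fn$.}

Return to $M$. Passing to a subsequence, we may assume that $s_n$ and $s_{n+1}$ are $j(L_n)$-equivalent for every $n$. Choose $Y$ in the club of Lemma \ref{move} and in the countably many clubs witnessing these equivalences. Evaluating the $j(e_{c(n)})$ and $j(e_\kappa)$ at $Y$ gives a code $c^*$ for $C_K$ and an ordinal $\kappa^*$, which we may assume bounds it, such that
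\[s_{n+1}\mathrel{j(\preceq^n)_{c^*\rest n,\kappa^*}}s_n\quad\text{for all }n.\]
Choose one $\sigma$ that contains the range of $c^*$ and for which II has winning strategies $\tau_n$ in all these games.

Define $z_n\in\sigma^\omega$ simultaneously by letting $z_n$ be the response of $\tau_n$ to $c^*(n)^\frown z_{n+1}$. This is a legitimate recursion, as $z_n(m)$ depends only on $z_{n+1}\rest m$. Put $c_n=(c^*\rest n)^\frown z_n$. Then $c_n\to c^*$, and
\[j(N^n)(s_{n+1},c_{n+1})\leq j(N^n)(s_n,c_n)\quad\text{for all }n.\]
Thus every norm is eventually constant on $(s_n,c_n)$.

For (1), run the same argument with $\sigma=\omega$, $c^*=x$ and $L_n={\preceq^n_{x\rest n,\omega}}$.
\end{proof}

\begin{corollary}\label{equal}
Suppose $(c_n,b)$ converges to $(c,b)$, and $A_{c_n}=A_b$ for all $n$. Then $A_c=A_b$.
\end{corollary}

\begin{proof}
Given $x$, take a subsequence and reals $x_n$ as in Lemma \ref{absorb}(1). By Lemma \ref{base}, $x\in A_c$ if and only if $x_n\in A_{c_n}=A_b$ for almost all $n$. By the same lemma, this holds if and only if $x\in A_b$.
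\end{proof}

Two convergent sequences have the same \emph{germ} if every norm has the same eventual value on both. A germ determines a limit. Since the characteristic function of each $P_\phi$ is a norm, a germ also determines a \emph{type}: the set of $\phi$ such that $s_i\in P_\phi$ for almost all $i$. A germ $q$ \emph{extends} $p$ if deleting the final entries from a representative of $q$ gives a representative of $p$.

Call an element of $\cH^M$ \emph{definable} if it is the unique solution of a $\Sigma_1$ formula over $(\cH^M,\in,j\circ\fn)$ with parameters in $\pi[\cH^{V[g]}]$. The structure is amenable, and the maps $\beta\mapsto\cH_\beta$ and $\beta\mapsto(j\circ\fn)\cap\cH_\beta$ are $\Sigma_1$. So if a $\Delta_0$ condition with definable parameters has a solution, the set of its solutions in the least $\cH_\beta$ containing one is definable. Call a germ definable if the set of its representatives in the least possible $\cH_\beta$ is definable.

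\begin{lemma}[Selection]\label{select}
Let $\cC$ be a nonempty definable set of convergent sequences of one shape, and let $b$ be a definable tuple. There are $(s^n_i)_{i<\omega}\in\cC$, with limits $s^n$, and numbers $i(n)$ such that:
\begin{enumerate}
\item the sequences $(s^n_{i(n)})_{n<\omega}$ and $(s^n,b)_{n<\omega}$ converge and have definable germs;
\item their limits are $s$ and $(s,b)$ for the same $s$;
\item if every member of $\cC$ extends a germ $p$, then so does $(s^n_{i(n)})_{n<\omega}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cC_0=\cC$. Obtain $\cC_{n+1}$ from $\cC_n$ by minimizing first the eventual value of the $n$th norm along the sequence, and then the value at $(\lim_i s_i,b)$ of the $n$th norm of that shape. The sequence $(\cC_n)$ is definable. Take the $n$th sequence from $\cC_{n+1}$, and take $i(n)$ so large that the first $n+1$ norms have reached their eventual values. The two germs are determined by the minimized values, so they are definable. Clause (2) holds because coordinates are norms, and (3) is immediate.
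\end{proof}

\begin{lemma}[Extension]\label{extend}
Let $p$ be a definable germ.
\begin{enumerate}
\item The real entries of its limit belong to $V[g]$. For every other entry $c$, we have $A_c\in\pi[\Gamma^{V[g]}]$.
\item If $\exists v\,\psi$ is in the type of $p$, where $v$ ranges over $\bR$ or over $\Gamma$, then $p$ has a definable extension whose type contains $\psi$.
\item For each $C\in\Gamma^{V[g]}$, the germ $p$ has a definable extension whose last limit entry $c$ satisfies $A_c=C_K$. The analogous statement holds for each real of $V[g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit is definable, and the relation $x\in A_c$ occurs in $\fn$. So (1) follows from Proposition \ref{capture}.

For (2), let $(s_i)$ represent $p$, and let $N^n$ be as in Lemma \ref{absorb}. The function $s\mapsto\min\{N^n(s,v):(s,v)\in P_\psi\}$ induces a norm in $V$ by Proposition \ref{envelope}. So its $j$-image is eventually constant on $(s_i)$. For large $i$, let $v_i$ minimize $j(N^i)(s_i,v)$ subject to $(s_i,v)\in P_\psi$. Then $(s_i,v_i)$ converges. Let $\cC$ consist of the convergent sequences in $P_\psi$ extending $p$ that lie in the least possible $\cH_\beta$, and take the diagonal germ from Lemma \ref{select}.

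For (3), let $b$ be the $\pi$-image of a code for $C$. By Lemma \ref{absorb}, there are convergent sequences extending $p$ whose last limit entry $c$ has $A_c=A_b$. Let $\cC$ consist of those in the least possible $\cH_\beta$, and apply Lemma \ref{select} to $\cC$ and $b$. By Corollary \ref{equal}, applied to $(s^n,b)$, the diagonal germ is as required. For a real, use Lemma \ref{absorb}(1) in the same way; here the requirement on the limit is a closed condition.
\end{proof}

\subsection{The proof of Theorem \ref{cond}}

Suppose there is no condensing family in $V$. Then $j\circ\fn$ is not condensing in $M$. So for some $\phi$ there are convergent sequences in $P_\phi$ whose limits are not in $P_\phi$. Apply Lemma \ref{select} to the set of those lying in the least possible $\cH_\beta$. We obtain definable germs $p^0_0$ and $p^1_0$ with the same limit, such that $\phi$ is in the type of the first and $\neg\phi$ is in the type of the second.

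Say that two germs \emph{match} if their limits have the same real entries and their other entries determine the same sets $A_c$. We construct chains $(p^0_n)$ and $(p^1_n)$ of definable germs, each extending its predecessor, such that $p^0_n$ and $p^1_n$ match. At each step we use Lemma \ref{extend}(2) to add a witness to an existential formula on one side. By Lemma \ref{extend}(1), the new limit object comes from $V[g]$. So Lemma \ref{extend}(3) lets us match it on the other side. By bookkeeping, we treat all existential formulas over $\bR$ and $\Gamma$ on both sides.

For $\epsilon<2$, let $\tau^\epsilon$ be the union of the types of the $p^\epsilon_n$. It is a complete type consistent with the theory of $j(\fM)$, and it has witnesses for quantifiers over $\bR$ and $\Gamma$. Every element of $j(\fM)$ is uniformly definable from ordinals and a member of $j(\Gamma)$. Hence, in a model of $\tau^\epsilon$, the elements definable from the variables form an elementary submodel $\fM^\epsilon$. Each of its reals, and each member of its $\Gamma$, is the value of a variable.

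The model $\fM^\epsilon$ is wellfounded. Indeed, an ordinal valued term induces a norm, so it has an eventual value along $p^\epsilon_n$ for large $n$, and this value does not depend on $n$. These values embed the ordinals of $\fM^\epsilon$ into the true ordinals. If $\fM$ is of the first kind, the norm induced by a term does not depend on which increasing tuple of indiscernibles is substituted into it. The same argument therefore shows that $\fM^\epsilon$ remains wellfounded when its indiscernibles are stretched to any ordinal length.

Let $\rho$ be the set of limit reals, and let $(B_m)$ list the limit sets. These are the same on both sides. By convergence and Lemma \ref{base}, each $\tau^\epsilon$ is correct about the digits of the limit reals and about their membership in the limit sets. So the transitive collapse of each $\fM^\epsilon$ has $\rho$ as its set of reals and $\Lambda=\{B_m\cap\rho:m<\omega\}$ as its $\Gamma$, and the two collapses assign the same values to the variables.

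If $\fM$ is of the first kind, both $\tau^0$ and $\tau^1$ are therefore the sharp of $L(\Lambda,\rho)$. If $\fM$ is of the second kind, both collapses are the least level of the hierarchy over $(\Lambda,\rho)$ that defines an unbounded function from $\rho$ into the Wadge ranks of $\Lambda$. In either case $\tau^0=\tau^1$. But $\phi\in\tau^0$ and $\neg\phi\in\tau^1$. This contradiction proves the theorem. \qed

\section{Putting it all together}

We return to $V$.

\begin{lemma}\label{skolem}
Let $\fM$ be as in Theorem \ref{cond}, and let $\psi$ be a formula. There are a sequence $\fn\in\cN^\omega$ and a partial function $F$ from tuples to $\Gamma$ such that the relation ``$y\in F(s)$'' is $\Sigma_1$ over $(\cH,\in,\fn)$ in a real parameter, and $F(s)$ is a witness whenever $s\in P_{\exists C\in\Gamma\,\psi}$.
\end{lemma}

\begin{proof}
Let $\fn$ enumerate a condensing family, enlarged to contain $P_\psi$, the coordinate norms and the relation $y\in A_c$. Given $s$, start with the set of $c$ such that $(s,c)\in P_\psi$ that lie in the least possible $\cH_\beta$. Minimize the norms at $(s,c)$ one after another, and choose $c_n$ from the $n$th resulting set. The sequence $(s,c_n)$ is $\fn$-convergent, and its limit $(s,c)$ does not depend on the choices. Since $\fn$ is condensing, $(s,c)\in P_\psi$. Put $F(s)=A_c$.
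\end{proof}

We will use the following piece of the fine structure of $L(\cH)$, which is proved exactly as for $L(\bR)$ in \cite[Section 1]{Scales}. For each $\alpha$ and each $k\geq1$ there is a partial function $h_k:\cH\times J_\alpha(\cH)\to J_\alpha(\cH)$, which is $\Sigma_k$ with parameters, such that each $h_k[\cH\times\{a\}]$ is a $\Sigma_k$-elementary substructure of $J_\alpha(\cH)$ containing $\cH\cup\{a\}$ and these parameters.

\begin{proposition}\label{regular}
Every function $\bR\to\Theta$ in $L(\Gamma,\bR)$ is bounded.
\end{proposition}

\begin{proof}
Otherwise there is a standard structure $\fM=J_\alpha(\cH)$ of the second kind. We first show that its predicates $P_\phi$ are locally $\OD$. For $\alpha=1$ this is Proposition \ref{envelope}, so assume $\alpha>1$.

Say that $\Sigma_k$-collection holds if, for each relation $R\subseteq\bR\times\cH$ that is $\Sigma_k$ with parameters over $\fM$, some $\cH_\beta$ contains a witness for every real in the domain of $R$. Let $n\geq1$ be least such that $\Sigma_n$-collection fails.

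\medskip\textit{Claim.} Every subset of $\cH$ that is $\Sigma_n$ over $\fM$ in ordinal parameters is locally $\OD$.

Let $Y\prec\fM$ be countable and contain the parameters. We find $X\prec_{\Sigma_{n-1}}\fM$ with $Y\subseteq X$ and $X\cap\cH=\cH_\beta$ for some $\beta<\Theta$, whose collapse has the form $J_{\alpha'}(\cH_\beta)$.

If $n>1$, take $X=h_{n-1}[\cH_\beta\times Y]$. By $\Sigma_{n-1}$-collection and $\cf(\Theta)>\omega$, a suitable $\beta$ is obtained by closing off in $\omega$ steps. If $n=1$, let $X$ be the rudimentary closure of the union of the sets
\[\mathrm{Hull}^{J_\nu(\cH)}\bigl(\cH_\beta\cup(Y\cap J_\nu(\cH))\bigr)\cup\{J_\nu(\cH)\},\qquad\nu\in Y,\ 1\leq\nu<\alpha.\]
Here the minimality of $\alpha$ allows us to close off.

Now $\Sigma_n$ statements pass upward from $Y$ to $X$ and from $X$ to $\fM$. So on $Y$ the given predicate agrees with one definable from ordinals over $J_{\alpha'}(\cH_\beta)$, which is $\OD$. The claim follows from Proposition \ref{envelope}.

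\medskip Take the $h_n$-hull of $\cH$ and the parameters of a failure of $\Sigma_n$-collection. By the minimality of $\alpha$, it collapses to $\fM$. So there is a partial surjection $h:\cH\to\fM$ that is $\Sigma_n$ in ordinals and some $b\in\cH$. With $b$ treated as a variable, the relations $h(u)\in h(v)$, $h(u)=h(v)$ and $h(u)=v$ on $\cH$ are locally $\OD$ by the claim. The set of $b$ for which they describe a copy of $\fM$ is first order definable from them over $\cH$. This is because $\cH$ detects illfoundedness, and a single sentence distinguishes $\fM$ from the other levels. By Proposition \ref{envelope}, each $P_\phi$ is locally $\OD$.

By minimizing ordinal parameters, we find an unbounded $f:\bR\to\Theta$ that is definable over $\fM$ from some $A_b$. Apply Lemma \ref{skolem} to the formula ``$C$ has Wadge rank $f(x)$''. By Proposition \ref{capture}, the set $\{(x,y):y\in F(b,x)\}$ is in $\Gamma$. But the Wadge ranks of its sections are cofinal in $\Theta$, a contradiction.
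\end{proof}

\begin{proof}[Proof of Theorem \ref{mainref}]
Let $\fM$ be the standard structure of the first kind. By Proposition \ref{regular} and $\cf(\Theta)>\omega$, there are cofinally many $\beta<\Theta$ such that the elements definable in $\fM$ from members of $\cH_\beta$ form an elementary substructure meeting $\cH$ in $\cH_\beta$. Its collapse is a level of $L(\cH_\beta)$. Hence every predicate on $\cH$ that is definable over $\fM$ is locally $\OD$.

Every set of reals in $L(\Gamma,\bR)$ is a section of such a predicate, so it belongs to $\Gamma$. By Fact \ref{ub}(1), $L(\Gamma,\bR)$ satisfies $\AD^+$. Each of its sets of reals lies in an inner model of $\AD_\bR$, by the proof of Corollary \ref{cross}, so it satisfies $\AD_\bR$. By Proposition \ref{regular}, its $\Theta$ is regular.

Now fix a tower extension and any small $g$. Suppose that $B\in\Gamma^{V[g]}$ and $j(\fM)\models\exists C\in j(\Gamma)\,\psi(B_K,C)$. Let $b\in V[g]$ be a code for $B$, and let $F$ be given by Lemma \ref{skolem}. Then $j(F)(\pi(b))$ is a witness, and by Proposition \ref{capture} it lies in $\pi[\Gamma^{V[g]}]$.

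It follows that the elements of $L(j(\Gamma),\bR^M)$ definable from indiscernibles, $j(\Gamma)$ and members of $\pi[\Gamma^{V[g]}]$ form an elementary substructure $X_g$. Its reals are $\bR_g$, and its sets of reals are $\pi[\Gamma^{V[g]}]$. So $X_g$ collapses to $L(\Gamma^\infty_g,\bR_g)$, with $B_K$ collapsing to $B$. This gives clause 1 of $\Sealing$ for $V[g]$, together with $\AD_\bR+$``$\Theta$ is regular''.

If $g$ and $h$ are small and $V[g]\subseteq V[h]$, then $X_g\prec X_h$. Thus $A\mapsto A_h$ embeds the sharp of $L(\Gamma^\infty_g,\bR_g)$ into the sharp of $L(\Gamma^\infty_h,\bR_h)$, and this defines in $V[h]$ the embedding required by clause 2. Finally, every condition in every poset belongs to a small generic once $\delta$ is large enough. So no condition forces a failure of these statements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Being $\OD$ is a $\Sigma_1$ property, so it is preserved in generic extensions. Under $\Rf$, the proof of Corollary \ref{cross} shows that only countably many reals are $\OD$.
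\end{proof}

\section{Open problems and questions}

Our argument does not cover the Proper Forcing Axiom, since we use both saturation and the end extensions of Lemma \ref{end}.

\begin{question}
Does $\mathsf{PFA}$, together with a proper class of Woodin cardinals, imply $\Sealing$?
\end{question}

The Woodin cardinals provide Facts \ref{ub} and \ref{ad} as well as the tower embeddings.

\begin{question}
Does $\MM$ alone imply $\Sealing$?
\end{question}

We have shown that each $L(\Gamma^\infty_g,\bR_g)$ with $g$ small embeds elementarily into $L(j(\Gamma^\infty),\bR^M)$. We have not shown the equality $j(\Gamma^\infty)=\Gamma^\infty_K$ required by $\mathsf{Tower\ Sealing}$ (see \cite{ST}, \cite{PTS}).

\begin{question}
Under the hypothesis of Theorem \ref{main}, must this equality hold at some Woodin cardinal?
\end{question}

\end{document}
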